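\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{examples*}{Examples}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\title[A linear group which is not an automorphism group]{A finitely presented linear group which is not the automorphism group of a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

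\begin{document}

\begin{abstract}
We construct a finitely presented subgroup of \(\SL_n(\Z)\) which is not commensurable with the group of components of the automorphism group of any projective variety, over any algebraically closed field. The reason is that every action of this group on a projective variety extends to a fixed group containing it with infinite index.
\end{abstract}

\maketitle

\section{Introduction}

Let \(X\) be a projective variety over an algebraically closed field \(k\). The characteristic is arbitrary, and a variety is only required to be reduced. The group \(\pi_0(\Aut(X)) = \Aut(X)/\Aut^0(X)\) acts with finite kernel on the lattice \(N^1(X)\) of line bundles modulo numerical equivalence. Up to a finite group, it is therefore a subgroup of some \(\GL_r(\Z)\). We are concerned with which subgroups arise.

\begin{examples*} Take \(k = \C\).
\begin{enumerate}
\item If \(E\) is an elliptic curve without complex multiplication, then \(\pi_0(\Aut(E^n)) \cong \GL_n(\Z)\). In particular, every subgroup of \(\GL_n(\Z)\) acts faithfully on a projective variety.
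\item There are K3 surfaces whose automorphism groups are not commensurable with any arithmetic group~\cite{totaro}.
\item Lesieutre~\cite{lesieutre} found a sixfold whose automorphism group is discrete and not finitely generated. The same is now known to happen for surfaces~\cite{do}, for rational varieties of dimension at least three~\cite{doy}, and for rational surfaces~\cite{doyz}.
\end{enumerate}
\end{examples*}

Lesieutre's variety is made by starting from a large group of automorphisms and discarding the unwanted ones, using products and blow-ups. In view of the first example, one might expect that any reasonable subgroup of \(\GL_n(\Z)\) can be isolated in this way. The corresponding expectation for the identity component is correct: in characteristic \(0\), every connected algebraic group is \(\Aut^0(X)\) for some \(X\)~\cite{brion}. As far as we know, no finitely generated subgroup of \(\GL_n(\Z)\) has previously been ruled out as a group of components. We show that even finite presentation is not enough.

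\begin{theorem}
\label{notaut}
For some \(n\) there is a finitely presented, torsion-free subgroup \(P \subset \SL_n(\Z)\) which is not isomorphic to \(\pi_0(\Aut(X))\) for any projective variety \(X\) over any algebraically closed field. More generally, no finite-index subgroup of \(P\) is a retract of a finite-index subgroup of \(\pi_0(\Aut(X))\).
\end{theorem}

The second statement excludes all groups commensurable with \(P\), as well as \(P \times H\) and \(P \ast H\) for any group \(H\). What goes wrong is that a variety on which \(P\) acts faithfully always has further automorphisms, which no construction can remove.

\begin{theorem}
\label{extension}
The group \(P\) has infinite index in a finitely presented group \(\Lambda \subset \SL_n(\Z)\) with the following properties, for all projective varieties \(X\) and \(Y\) over an algebraically closed field.
\begin{enumerate}
\item Every homomorphism \(P \to \Aut(X)\) extends uniquely to \(\Lambda\).
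\item For the extended actions, every \(P\)-invariant closed subscheme of \(X\) is \(\Lambda\)-invariant, and every \(P\)-equivariant morphism \(X \to Y\) is \(\Lambda\)-equivariant.
\end{enumerate}
\end{theorem}

Theorem~\ref{extension} has a linear ancestor. Grothendieck~\cite{grothendieck} proved that if an inclusion of finitely generated groups induces an isomorphism of profinite completions, then the two groups have the same linear representations. Proper inclusions of this kind between residually finite groups were found by Platonov and Tavgen'~\cite{pt}, and finitely presented ones by Bridson and Grunewald~\cite{bg}. Our pair \(P \subset \Lambda\) is a fiber product of the type they used. Grothendieck's argument does not apply directly to \(\Aut(X)\), since this group scheme need not be of finite type. A profinite limit of automorphisms of growing degree has no evident reason to be algebraic.

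Here is the idea of the proof. Suppose that \(P\) acts on \(X\). By Grothendieck's theorem, the action on \(N^1(X)\) extends to \(\Lambda\), so each element of \(\Lambda\) gives a matrix. We must show that this matrix comes from an automorphism, although at the outset we do not even know that it preserves the ample cone. We do not construct the automorphism. Instead, we observe that an algorithm can decide whether a given matrix comes from one. The elements of \(\Lambda\) which pass this test form a subgroup containing \(P\), and we choose the groups so that no proper subgroup of \(\Lambda\) containing \(P\) can be recognized by an algorithm.

The proof of Theorem~\ref{notaut} takes three steps. We first give the algorithm, then construct the groups, and finally combine the two. In Section~\ref{actions} we pass from matrices to actions and prove Theorem~\ref{extension}. These results are only an obstruction. We do not characterize the groups \(\pi_0(\Aut(X))\), and we do not settle whether they are finitely generated when \(X\) is minimal or is defined over a finite field.

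\section*{Step 1: Recognizing the matrices of automorphisms}

For \(a \in \Aut(X)\), write \(a_\ast = (a^{-1})^\ast\) for its action on \(N^1(X)\), and set
\[
A(X) = \{a_\ast : a \in \Aut(X)\} \subset \GL(N^1(X)), \qquad K = \{a \in \Aut(X) : a_\ast = \id\}.
\]
We recall some standard facts. The group \(N^1(X)\) is free abelian of finite rank \(r\). The Euler characteristic of a line bundle depends only on its numerical class, and is given by a polynomial \(\chi\) on \(N^1(X)\) with rational coefficients~\cite{kleiman}.

Fix a very ample line bundle \(L\). Taking graphs identifies the automorphism scheme with an open subscheme of the Hilbert scheme of \(X \times X\). The automorphisms whose graphs have a given Hilbert polynomial with respect to \(L \boxtimes L\) form a quasi-projective scheme, which is open and closed in the automorphism scheme. If \(a_\ast = g\), the Hilbert polynomial of the graph of \(a\) is
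\begin{equation}
\label{hilbpoly}
\Phi_g(m) = \chi\bigl(m(L + g^{-1}L)\bigr).
\end{equation}
Since \(K\) contains \(\Aut^0(X)\) and all its elements have polynomial \(\Phi_{\id}\), it is a union of finitely many components of \(\Aut(X)\). Thus \(\pi_0(\Aut(X)) \to A(X)\) has finite kernel.

The next proposition rests on the fact that automorphisms of bounded degree can be found effectively. Closely related computations with Hilbert schemes appear in~\cite{ptv} and~\cite{yasuda}.

\begin{proposition}
\label{recursive}
Fix a projective variety \(X\) and a basis of \(N^1(X)\). There is an algorithm which decides whether a given matrix \(g \in \GL_r(\Z)\) lies in \(A(X)\).
\end{proposition}

\begin{proof}
Neither \(N^1(X)\) nor the set of components of \(\Aut(X)\) changes under an extension of algebraically closed fields. We may thus assume that \(k\) is the algebraic closure of a finitely generated field. Then \(k\) is a computable field, and quantifier elimination decides every first-order statement about \(k\) with coefficients in \(k\).

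The algorithm is allowed to depend on \(X\), so we may build into it the following finite data:
\begin{itemize}
\item the ideal of \(X\) in the embedding \(X \subset \P^N\) given by \(L\), the class of \(L\), and the polynomial \(\chi\);
\item projective embeddings of \(X\) by line bundles \(L_1,\ldots,L_r\) spanning \(N^1(X)_\Q\), and integral curves \(C_1,\ldots,C_r\) spanning the dual space, together with their classes;
\item a quasi-projective variety whose points are the elements of \(K\), and equations for the constructible set \(\{(\kappa,x,\kappa(x)) : \kappa \in K,\ x \in X\}\).
\end{itemize}

For \(d \geq 1\), let \(M\) be the dimension of the space of forms of bidegree \((d,d)\) on \(\P^N \times \P^N\). An \(M\)-tuple \(t\) of such forms cuts out a closed subscheme \(Z_t \subset X \times X\). Call \(t\) \emph{admissible} if both projections \(Z_t \to X\) are bijective on \(k\)-points and injective on Zariski tangent spaces. This is a first-order condition on the coefficients of \(t\), and it can be written down given \(d\).

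A projective morphism which is injective on points and on tangent spaces is a closed immersion. A surjective closed immersion into a reduced scheme is an isomorphism. Hence \(t\) is admissible exactly when \(Z_t\) is the graph of an automorphism \(a_t\). Let \(S_d\) be the set of automorphisms obtained in this way. We need three observations.

First, the matrix \((a_t)_\ast\) can be computed from \(t\). Elimination gives equations for the image of the curve \(a_t(C_j)\) in the embedding defined by \(L_i\). The degree of this image is \(a_t^\ast L_i \cdot C_j\), and these \(r^2\) numbers determine the matrix.

Second, \(S_d\) meets only finitely many cosets of \(K\). Indeed, the \(Z_t\) are the fibers of one projective family over an affine space, so they have only finitely many Hilbert polynomials. Hence \(S_d\) meets finitely many components of \(\Aut(X)\), and each component lies in a coset of \(K\).

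Third, for given admissible tuples \(t_1,\ldots,t_s\), we can decide whether
\begin{equation}
\label{cover}
S_d \subset a_{t_1}K \cup \cdots \cup a_{t_s}K.
\end{equation}
Since \(X\) is reduced, an automorphism is determined by its values on \(k\)-points. So \eqref{cover} says that for every admissible \(t\) there are \(i \leq s\) and \(\kappa \in K\) such that \((x, a_{t_i}(\kappa(x))) \in Z_t\) for all \(x \in X\). This is a first-order statement.

Now let \(g\) be given, and compute the polynomial \(\Phi_g\) of \eqref{hilbpoly}. By a theorem of Mumford~\cite[Lecture 14]{mumford}, the Castelnuovo--Mumford regularity of an ideal sheaf on a fixed projective space is bounded by a fixed polynomial in the coefficients of its Hilbert polynomial. Applying this to the Segre embedding of \(\P^N \times \P^N\), we compute an integer \(d \geq 1\) such that every closed subscheme of \(X \times X\) with Hilbert polynomial \(\Phi_g\) is cut out by forms of bidegree \((d,d)\). Every automorphism \(a\) with \(a_\ast = g\) then belongs to \(S_d\).

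Run through all finite lists of admissible tuples until one satisfying \eqref{cover} is found. The search ends, by the second observation. Then \(g \in A(X)\) if and only if \(g\) is one of the matrices \((a_{t_i})_\ast\).
\end{proof}

\begin{remark}
The class \(g\) bounds the degree of the automorphism sought, and this is essential. Poonen~\cite{poonen} has shown that no algorithm decides whether a variety has an automorphism carrying a given point into a given subvariety.
\end{remark}

\section*{Step 2: A subgroup which no algorithm can separate}

Call a subgroup \(R\) of a finitely generated group \emph{recursive} if there is an algorithm deciding whether a word in the generators represents an element of \(R\). This does not depend on the generating set. A normal subgroup is recursive exactly when the quotient has solvable word problem. Subgroups of finite index are recursive, and a recursive subgroup of one of them is recursive in the whole group.

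Miller~\cite{miller} constructed a nontrivial finitely presented group none of whose nontrivial quotients has solvable word problem. We need such a group with good homological properties, and so we repeat his use of recursively inseparable sets while keeping track of classifying spaces. The final passage to a universal central extension is the device used in~\cite{bg} and~\cite{bridson}. We quote two results.
\begin{itemize}
\item (Sapir~\cite{sapir}) A finitely generated group with an aspherical recursive presentation embeds in a group with a finite aspherical presentation.
\item (Burger--Mozes~\cite{bm}) There is a simple group \(B\) which has a finite classifying space and contains a free group of rank two.
\end{itemize}

\begin{lemma}
\label{groupQ}
There is an infinite group \(Q\) of type \(F_3\), with \(H_2(Q,\Z) = 0\), such that no nontrivial quotient of \(Q\) has solvable word problem. In particular, \(Q\) has no nontrivial finite quotient.
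\end{lemma}

\begin{proof}
Choose disjoint recursively enumerable sets \(I, J \subset \mathbb N\) such that no recursive set contains \(I\) and is disjoint from \(J\). Put \(y_i = x^{-i}yx^i\) and \(y_i' = x'^{-i}y'x'^i\), and let
\[
U_0 = \langle x,y,x',y',w \mid y_i = y_i' \ (i \in I), \quad y_i = y_i'w \ (i \in J) \rangle.
\]
The left sides of the relations freely generate a subgroup of \(F(x,y)\). The right sides freely generate a subgroup of \(F(x',y',w)\), as one sees by setting \(w = 1\). So \(U_0\) is an amalgam of two free groups over a free subgroup, and \(w \neq 1\) in \(U_0\). The presentation complex is homotopy equivalent to the associated graph of spaces, and is therefore aspherical. The words \(u_i = y_i'^{-1}y_i\) satisfy
\begin{equation}
\label{inseparable}
u_i = 1 \ \text{ for } i \in I, \qquad u_i = w \ \text{ for } i \in J.
\end{equation}

The set of relators is recursively enumerable. To make it recursive, add a generator \(z\) and the relator \(z\), and multiply the \(m\)th relator in an enumeration by \(z^m\). This does not change the homotopy type of the presentation complex. By Sapir's theorem, \(U_0\) embeds in a group \(U_1\) with a finite classifying space. The group \(U_1\) is torsion-free; let \(x_1,\ldots,x_l\) be nontrivial elements generating it.

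We next make \(w\) a normal generator. Let \(U_2 = U_1 \ast \langle x_0 \rangle\), with \(x_0\) of infinite order, and set \(v = x_0wx_0^{-1}\). For each \(0 \leq i \leq l\), the elements \(v\) and \(x_i\) freely generate a subgroup of \(U_2\). For each such \(i\), amalgamate \(U_2\) with a copy \(B_i\) of \(B\), identifying \(\langle v,x_i \rangle\) with a free subgroup of rank two in \(B_i\). The resulting group \(Q_0\) contains \(U_2\) and has a finite classifying space. In a quotient of \(Q_0\) where \(w = 1\), we have \(v = 1\). Every simple group \(B_i\) then has trivial image, hence so does every \(x_i\), and the quotient is trivial.

Suppose that a quotient of \(Q_0\) has solvable word problem. The set of \(i\) for which \(u_i\) is trivial in this quotient is recursive. By \eqref{inseparable} it contains \(I\), and it is disjoint from \(J\) unless \(w\) is trivial in the quotient. So \(w\) is trivial there, and the quotient is trivial. Applying this to the abelianization shows that \(Q_0\) is perfect.

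Let \(Q\) be the universal central extension of \(Q_0\). It is perfect, and \(H_2(Q,\Z) = 0\). It is an extension of \(Q_0\) by the finitely generated abelian group \(H_2(Q_0,\Z)\), so it is infinite and of type \(F_3\). Suppose that a quotient \(\bar Q\) of \(Q\) has solvable word problem. An element of \(\bar Q\) is central if and only if it commutes with the generators, so the quotient of \(\bar Q\) by its center has solvable word problem too. This last group is a quotient of \(Q_0\), and hence is trivial. Thus \(\bar Q\) is abelian and perfect, and so trivial.
\end{proof}

For a surjection \(\pi : G \to Q\), write
\[
G \times_Q G = \{(g,h) \in G \times G : \pi(g) = \pi(h)\}.
\]
We use three further results.
\begin{itemize}
\item (Rips; Haglund--Wise~\cite[\S 10]{hw}) Every finitely presented group is the quotient of a torsion-free hyperbolic subgroup \(G\) of some \(\SL_m(\Z)\) by a finitely generated normal subgroup.
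\item (Baumslag--Bridson--Miller--Short~\cite{bbms}) If \(\ker \pi\) is finitely generated, \(G\) is finitely presented, and \(Q\) is of type \(F_3\), then \(G \times_Q G\) is finitely presented.
\item (Platonov--Tavgen'~\cite{pt}; Bridson--Grunewald~\cite[Theorem 5.1]{bg}) Suppose that \(G\) is finitely generated, and that \(Q\) is finitely presented, has no nontrivial finite quotient, and satisfies \(H_2(Q,\Z) = 0\). Then \(G \times_Q G \subset G \times G\) induces an isomorphism of profinite completions.
\end{itemize}

Take \(Q\) as in Lemma~\ref{groupQ}, take \(\pi : G \to Q\) as in the first of these results, and set
\[
P = G \times_Q G, \qquad \Lambda = G \times G \subset \SL_{2m}(\Z).
\]
Both groups are finitely presented, torsion-free, and residually finite. The index of \(P\) in \(\Lambda\) is infinite because \(Q\) is infinite, and \(\widehat P \to \widehat \Lambda\) is an isomorphism.

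If \(P_1 \subset P\) has finite index, let \(\Lambda_1\) be the intersection of \(\Lambda\) with the closure of \(P_1\) in \(\widehat\Lambda\). Then \(\Lambda_1\) has finite index in \(\Lambda\), and \(\widehat P_1 \to \widehat\Lambda_1\) is an isomorphism. For \(P_1 = P\) we get \(\Lambda_1 = \Lambda\). The isomorphism of completions will be used through the following consequences.
\begin{enumerate}
\item[(a)] The only finite-index subgroup of \(\Lambda_1\) containing \(P_1\) is \(\Lambda_1\).
\item[(b)] Every homomorphism from \(P_1\) to a finite group extends to \(\Lambda_1\).
\item[(c)] Two homomorphisms from \(\Lambda_1\) to a residually finite group which agree on \(P_1\) are equal.
\end{enumerate}

\begin{lemma}
\label{norecursive}
The only recursive subgroup of \(\Lambda_1\) containing \(P_1\) is \(\Lambda_1\).
\end{lemma}

\begin{proof}
Let \(R\) be such a subgroup, and suppose first that \(P_1 = P\). The subgroup
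\[
N = \{g \in G : (g,1) \in R\}
\]
is recursive and contains \(\ker \pi\). It is normal in \(G\), because \(R\) contains \((h,h)\) for every \(h \in G\). So \(G/N\) is a quotient of \(Q\) with solvable word problem, and \(N = G\). As \(\Lambda\) is generated by \(G \times 1\) and \(P\), we conclude that \(R = \Lambda\).

In general, put \(R_0 = \bigcap_{p \in P} pRp^{-1}\). Since \(R\) contains \(P_1\), this is an intersection of finitely many conjugates of \(R\), and so is recursive in \(\Lambda\). It is normalized by \(P\) and contains a finite-index subgroup of \(P\). Hence \(R_0P\) is a subgroup of \(\Lambda\) which is a finite union of cosets of \(R_0\), and it too is recursive. By the first case \(R_0P = \Lambda\). Therefore \(R\) has finite index in \(\Lambda_1\), and \(R = \Lambda_1\) by (a).
\end{proof}

\section*{Step 3: A group which is not $\pi_0(\Aut(X))$}

Grothendieck's theorem~\cite[Th\'eor\`eme 1.2]{grothendieck} says that if a homomorphism of finitely generated groups induces an isomorphism of profinite completions, then restriction is an equivalence between their categories of representations on finitely presented modules over any commutative ring. In particular, every homomorphism \(P_1 \to \GL_r(\Z)\) extends to \(\Lambda_1\).

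\begin{proposition}
\label{matrices}
Let \(X\) be a projective variety, and let \(P_1 \subset P\) have finite index. Every homomorphism \(P_1 \to A(X)\) extends to a homomorphism \(\Lambda_1 \to A(X)\).
\end{proposition}

\begin{proof}
Extend the given homomorphism to \(\rho : \Lambda_1 \to \GL(N^1(X))\), and let \(R = \rho^{-1}(A(X))\). This is a subgroup of \(\Lambda_1\) containing \(P_1\). Given a word in the generators of \(\Lambda_1\), we can compute its image under \(\rho\) by multiplying matrices, and then apply Proposition~\ref{recursive}. So \(R\) is recursive, and \(R = \Lambda_1\) by Lemma~\ref{norecursive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{notaut}]
Suppose that \(H \subset \pi_0(\Aut(X))\) and \(P_1 \subset P\) have finite index, and that there are homomorphisms \(\sigma : P_1 \to H\) and \(\tau : H \to P_1\) with \(\tau \circ \sigma = \id\). Let \(H^\ast\) be the image of \(H\) in \(A(X)\), a subgroup of finite index. The kernel of \(H \to H^\ast\) is finite and \(P_1\) is torsion-free, so \(\tau\) factors through a homomorphism \(\tau^\ast : H^\ast \to P_1\).

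By Proposition~\ref{matrices}, the composition \(P_1 \to H \to H^\ast\) extends to \(\rho : \Lambda_1 \to A(X)\). The subgroup \(\rho^{-1}(H^\ast)\) has finite index and contains \(P_1\), so \(\rho\) takes values in \(H^\ast\) by (a). Now
\[
\tau^\ast \circ \rho : \Lambda_1 \to P_1 \subset \Lambda_1
\]
agrees with the identity on \(P_1\), and by (c) it is the identity of \(\Lambda_1\). This forces \(P_1 = \Lambda_1\), which is impossible since \(P\) has infinite index in \(\Lambda\).
\end{proof}

\section{Extending actions}
\label{actions}

Proposition~\ref{matrices} attaches to each element of \(\Lambda\) an automorphism, but only up to the group \(K\), which may have positive dimension. We now show that these automorphisms can be chosen so as to form an action. Since \(K\) is of finite type, we can adapt Grothendieck's method for linear representations: extend the action over finite rings, pass to a complete local ring, and descend.

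We will use the following consequence of Krull's intersection theorem. A scheme of finite type over \(\Z\) has finitely many points with values in each finite ring, and a closed subscheme of it is determined by its points with values in finite rings. Indeed, the quotients of its local rings at closed points by powers of the maximal ideal are finite.

Let \(R\) be a finitely generated integral domain, and let \(\cX\) be a flat projective \(R\)-scheme. Its automorphism functor is represented by a separated group scheme \(\cA\), locally of finite presentation over \(R\). After the choice of a relatively very ample line bundle, \(\cA\) is the disjoint union of quasi-projective schemes \(\cA^\Phi\), indexed by the Hilbert polynomial of the graph. Because \(\cA\) is separated, an inclusion \(S' \subset S\) of \(R\)-algebras induces an inclusion \(\cA(S') \subset \cA(S)\).

The first assertion of the next lemma is due to Bass and Lubotzky~\cite{bl}.

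\begin{lemma}
\label{unique}
For every \(R\)-algebra \(S\), the finitely generated subgroups of \(\cA(S)\) are residually finite. Consequently, two homomorphisms \(\Lambda \to \cA(S)\) which agree on \(P\) are equal.
\end{lemma}

\begin{proof}
A finitely generated subgroup lies in \(\cA(S')\) for some finitely generated subalgebra \(S' \subset S\). The scheme \(\cX_{S'}\) is of finite type over \(\Z\), and \(\cA(S')\) permutes its points with values in each finite ring. If an automorphism fixes all of these points, then its fixed subscheme is all of \(\cX_{S'}\), and it is the identity. This proves the first assertion. The images of two homomorphisms from \(\Lambda\) lie in a common finitely generated subgroup, so the second follows from (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
Let \(\phi : P \to \Aut(X)\) be a homomorphism. By Proposition~\ref{matrices}, there is a homomorphism \(\rho : \Lambda \to A(X)\) with \(\rho(p) = \phi(p)_\ast\) for all \(p \in P\). Choose generators \(\lambda_1,\ldots,\lambda_s\) of \(\Lambda\) and automorphisms \(a_i\) with \((a_i)_\ast = \rho(\lambda_i)\). Let
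\[
\Delta \subset \Aut(X) \times \Lambda
\]
be the subgroup generated by the pairs \((a_i,\lambda_i)\) and the pairs \((\phi(p),p)\) for \(p \in P\). It is finitely generated, it surjects onto \(\Lambda\), and every \((a,\lambda) \in \Delta\) satisfies \(a_\ast = \rho(\lambda)\).

Choose a finitely generated subring \(R \subset k\) and a flat projective model \(\cX\) of \((X,L)\) over \(R\), to which the automorphisms in a finite generating set of \(\Delta\) extend. Then \(\Delta \subset \cA(R) \times \Lambda\). If \((a,1) \in \Delta\), then \(a_\ast = \id\). By \eqref{hilbpoly} and the connectedness of \(\Spec R\), such an \(a\) lies in \(\cA^\Phi(R)\), where \(\Phi = \Phi_{\id}\).

\smallskip
\emph{Extension over finite rings.} Fix a maximal ideal \(\fm \subset R\), and let \(R_j = R/\fm^j\), a finite ring. Let \(\Delta_j\) be the image of \(\Delta\) in \(\cA(R_j) \times \Lambda\), and let \(\iota_j : P \to \Delta_j\) be induced by \(p \mapsto (\phi(p),p)\). The kernel \(F_j\) of \(\Delta_j \to \Lambda\) is contained in the finite set \(\cA^\Phi(R_j) \times \{1\}\). The group \(\Delta_j\) is residually finite, by Lemma~\ref{unique} and the residual finiteness of \(\Lambda\). So there is a surjection \(\theta : \Delta_j \to D\) onto a finite group which is injective on \(F_j\).

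By (b), the homomorphism \(\theta \circ \iota_j\) extends to \(\psi : \Lambda \to D\). We now have two homomorphisms from \(\Lambda = \Delta_j/F_j\) to \(D/\theta(F_j)\), one induced by \(\theta\) and the other by \(\psi\). They agree on \(P\), so they are equal by (c). As \(\theta\) is injective on \(F_j\), each \(\lambda \in \Lambda\) therefore has exactly one lift \(\delta(\lambda) \in \Delta_j\) with \(\theta(\delta(\lambda)) = \psi(\lambda)\). By this uniqueness, \(\delta\) is a homomorphism extending \(\iota_j\). Its first coordinate is a homomorphism
\[
\phi_j : \Lambda \to \cA(R_j)
\]
which extends the reduction of \(\phi\) modulo \(\fm^j\).

\smallskip
\emph{Passage to the limit.} By Lemma~\ref{unique}, the reduction of \(\phi_{j+1}\) is \(\phi_j\). Let \(\widehat R = \varprojlim R_j\). A point of \(\cA\) with values in a local ring factors through any affine open set containing the image of the closed point, so \(\cA(\widehat R) = \varprojlim \cA(R_j)\). The \(\phi_j\) thus define a homomorphism \(\widehat\phi : \Lambda \to \cA(\widehat R)\) extending \(\phi\).

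\smallskip
\emph{Descent.} The map \(R_\fm \to \widehat R\) is faithfully flat. Put \(S = \widehat R \otimes_{R_\fm} \widehat R\). The two maps \(\widehat R \to S\) turn \(\widehat\phi\) into two homomorphisms \(\Lambda \to \cA(S)\). These agree on \(P\), since \(\phi\) is defined over \(R\), and so they are equal by Lemma~\ref{unique}. By faithfully flat descent of morphisms, \(\widehat\phi\) takes values in \(\cA(R_\fm)\). Since \(R_\fm \subset k\), we obtain a homomorphism \(\Lambda \to \Aut(X)\) extending \(\phi\). It is unique by Lemma~\ref{unique} with \(S = k\). This proves (1).

\smallskip
For (2), let \(Z \subset X\) be a \(P\)-invariant closed subscheme. After enlarging \(R\), we may assume that \(\Lambda\) acts on \(\cX\) and that \(Z\) has a \(P\)-invariant model \(\cZ \subset \cX\). For each finite ring \(T\), the group \(\Lambda\) acts on the finite set \(\cX(T)\). By (a), the groups \(P\) and \(\Lambda\) induce the same group of permutations of this set. So \(\Lambda\) preserves \(\cZ(T)\) for every \(T\), and hence preserves \(\cZ\) and \(Z\). The assertion about morphisms follows by applying this to the graph in \(X \times Y\), with the diagonal action of \(\Lambda\).
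\end{proof}

If finite presentation is not required, the same phenomenon can be found on a familiar variety.

\begin{corollary}
\label{kthree}
Let \(S\) be a complex projective surface such that \(\Aut(S)\) contains a nonabelian free group, for instance a general K3 surface of type \((2,2,2)\) in \((\P^1)^3\)~\textup{\cite{cantat}}. There are finitely generated subgroups \(P' \subset \Lambda' \subset \Aut(S \times S)\), with \(P'\) of infinite index in \(\Lambda'\), for which the conclusions of Theorems~\ref{notaut} and~\ref{extension} concerning varieties hold.
\end{corollary}

\begin{proof}
Choose a free subgroup \(F \subset \Aut(S)\) of finite rank which surjects onto the group \(Q\) of Lemma~\ref{groupQ}, and set \(P' = F \times_Q F\) and \(\Lambda' = F \times F\). The group \(P'\) is generated by the diagonal copy of \(F\) and the elements \((\omega,1)\), where \(\omega\) runs through a finite set of relators for \(Q\). Both groups are torsion-free and residually finite, the index is infinite, and \(\widehat{P'} \to \widehat{\Lambda'}\) is an isomorphism by the result quoted in Step 2. The proofs of Lemma~\ref{norecursive} and of the two theorems used nothing beyond these properties and the description as a fiber product over \(Q\).
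\end{proof}

In particular, whatever products, blow-ups, covers, or projective bundles one forms starting from \(S \times S\), as long as \(P'\) still acts, so does all of \(\Lambda'\).

\begin{remark}
We do not know whether Theorem~\ref{extension} holds for every inclusion of finitely generated groups which induces an isomorphism of profinite completions. Our proof depends on the unsolvability of the word problem, and says nothing about the fiber products obtained from Higman's four-generator group. A geometric proof would have to explain why the extended action on \(N^1(X)\) preserves the ample cone.
\end{remark}

\end{document}
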